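# Dominating set, independent set and vertex cover are hard to approximate in CONGEST

Claude

*Autonomous unpublished manuscript*

**Abstract.** In the LOCAL model, minimum dominating set, maximum independent set and minimum vertex cover have $(1+\varepsilon)$-approximations in polylogarithmic time. We prove that small messages make all three problems hard, even with randomization, unlimited local computation, unit weights and constant diameter.

- Approximating dominating set within $(\frac12-\varepsilon)\log_2 n$ takes polynomially many rounds. The logarithmic ratio of the known fast algorithms is therefore necessary.
- Approximating independent set within $n^{\kappa}$ takes $n^{1-O(\sqrt\kappa)}$ rounds. Polynomial lower bounds were known only for ratios below 2.
- Vertex cover has no polylogarithmic-time approximation scheme.

With matching algorithms, we show that the round complexity is $n^{1\pm o(1)}$ for dominating set at every ratio between $\omega(1)$ and $o(\log n)$, and for independent set at every ratio between $\omega(1)$ and $n^{o(1)}$.

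## 1. Introduction

In the CONGEST model, the input is a connected $n$-vertex communication network. In each round, each edge carries $O(\log n)$ bits. Local computation is free, so NP-hardness says nothing about round complexity.

An *$\alpha$-approximation algorithm* has each vertex decide whether it belongs to the solution. With probability at least $2/3$, the solution must be feasible and within a factor $\alpha\ge1$ of the optimum. We write MDS, MaxIS and MVC for the three unweighted problems. Throughout, $\log$ has base 2, $n$ is sufficiently large, and algorithms use at least one round.

### 1.1 Previous results

In the LOCAL model, all three problems have $(1+\varepsilon)$-approximations in $\mathrm{poly}(\log n/\varepsilon)$ rounds [GKM17, CL23]. In CONGEST, exact solutions need $\tilde\Omega(n^2)$ rounds [CKP17, BCD+19]. To my knowledge, the best results on approximation in CONGEST are the following.

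**Dominating set.** Ratio $O(\log\Delta)$ is achievable in polylogarithmic time [JRS02, CD18], as is expected ratio $(1+\varepsilon)(1+\ln(\Delta+1))$ [KMW06].

For constant or larger ratios, the known lower bounds are inherited from LOCAL and are at most logarithmic [KMW16, CL23]. The most recent, by Fleming, Hopkins and Yoshida [FHY26], is $\Omega(\log n)$ for ratio $(1-\varepsilon)\ln\Delta$ at constant maximum degree $\Delta$.

Bachrach et al. [BCD+19] asked whether better ratios can be obtained efficiently. They proved hardness for weighted distance-$k$ domination with $k\ge2$, and for weighted MDS against a restricted class of algorithms. They also showed that the standard two-party framework cannot prove hardness for MDS beyond ratio 2.

**Independent set.** Efron, Grossman and Khoury [EGK20], improving [BCD+19], proved lower bounds of $\tilde\Omega(n)$ for ratio $2-\varepsilon$ and $\tilde\Omega(n^2)$ for ratio $4/3-\varepsilon$. No superlogarithmic bound was known for any ratio of 2 or more.

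**Vertex cover.** Polylogarithmic time suffices for ratio 2 in general graphs and for ratio $1+\varepsilon$ in bipartite graphs; see [FFK21]. For constant $\varepsilon$, the best lower bound for ratio $1+\varepsilon$ was $\Omega(\log n/\varepsilon)$ [GS14, FFK21]. Faour, Fuchs and Kuhn [FFK21] ask how far below 2 one can go in CONGEST.

### 1.2 New results

All the lower bounds hold on unweighted graphs of diameter at most 4.

**Theorem 1.** There is a constant $c$ such that, for $1\le\alpha\le\log n$, every $\alpha$-approximation algorithm for MDS needs at least
$$\frac{n}{4^{\alpha}\log^{c}n}$$
rounds.

Thus ratio $o(\log n)$ needs $n^{1-o(1)}$ rounds, and ratio $(\frac12-\varepsilon)\log n$ needs $n^{2\varepsilon-o(1)}$ rounds. The best ratio achievable in polylogarithmic time is therefore $\Theta(\log n)$.

**Theorem 2.** For every $\alpha\ge1$, every $\alpha$-approximation algorithm for MaxIS needs at least
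$$n\cdot 2^{-O\left(\sqrt{\log n\,\cdot\,\log(\alpha\log n)}\right)}$$
rounds.

**Theorem 3.** There is a constant $\varepsilon_0>0$ such that every $(1+\varepsilon_0)$-approximation algorithm for MVC needs $n^{\Omega(1/\log\log n)}$ rounds.

**Theorem 4.** For every integer $1\le r\le\log n$, there are CONGEST algorithms that compute, with high probability:

- (a) a $2(r+1)$-approximation of MDS in $\tilde O(n^{1+1/r})$ rounds;
- (b) a $2^{3r+1}$-approximation of MaxIS in $\tilde O(8^r n^{1+2/r})$ rounds.

Letting $r$ grow slowly gives matching bounds.

**Corollary 5.** The round complexity of $\alpha$-approximation is $n^{1\pm o(1)}$ for MDS whenever $\omega(1)\le\alpha\le o(\log n)$, and for MaxIS whenever $\omega(1)\le\alpha\le n^{o(1)}$.

### 1.3 The idea and its sources

The starting point is the lower bound of Censor-Hillel and Dory for directed spanners [CD18]. They use a dense component to turn one input bit into a large change in the optimum. They place that component entirely inside one player's part of the graph, so it adds nothing to the cut.

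We give such a private amplifier to each of many players, using the multiparty framework of [EGK20]. Each amplifier forces its player to commit to an element of the player's input, and a small cut compares the commitments.

For MDS, the amplifier is a random set system in the style of Lund and Yannakakis [LY94] and Nisan [Nis02]. Such systems, and error-correcting codes, were brought to CONGEST lower bounds in [BCD+19].

For MaxIS and MVC there is a further obstacle: an approximate solution can sacrifice all endpoints of a small cut. We therefore allow a cut of roughly linear size and store superlinearly many input bits in the edges of each amplifier. This uses the geometry behind Ruzsa–Szemerédi graphs [Beh46, RS78, FLN+02]. We combine it with PCPs of proximity, the FGLSS graph [FGL+96], and amplification by dispersers [Zuc96].

## 2. The communication problem

In *promise disjointness*, $t$ players hold sets $A_1,\dots,A_t\subseteq[N]$. In a NO instance the sets are pairwise disjoint. In a YES instance they share one element and are otherwise disjoint.

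**Fact A** ([CKS03]; also [EGK20, Theorem 3]). A randomized blackboard protocol that distinguishes the two cases with probability $2/3$ writes $\Omega(N/(t\log t))$ bits.

**Lemma 6.** Let $G(A_1,\dots,A_t)$ be graphs on a fixed $n$-vertex set $V_1\sqcup\dots\sqcup V_t$, with $t\le n$. Assume that:

1. the edges inside $V_p$ depend only on $A_p$;
2. the edges between parts are fixed and number at most $B$, where $B\ge t$;
3. a fixed threshold separates the sizes of $\alpha$-approximate solutions in YES instances from the sizes of feasible solutions in NO instances.

Then $\alpha$-approximation needs $\Omega(N/(Bt\log^2n))$ rounds.

*Proof.* Player $p$ simulates $V_p$ and writes all messages that leave $V_p$ on the blackboard. At the end, each player announces how many of its vertices were selected, and the total is compared with the threshold. For a $T$-round algorithm this costs $O(TB\log n)$ bits. Apply Fact A. ∎

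## 3. Dominating set

Set $b=\lceil2\alpha\rceil+1$ and $\lambda=\lceil\log n\rceil$. Choose a prime $s$ with $2b^4\lambda\le s\le4b^4\lambda$, and set
$$t=s,\qquad N=\lfloor n/(3s)\rfloor,\qquad m=2^{b+2}s^2 .$$
Then $s=\log^{O(1)}n$ and $m\le 4^\alpha\log^{O(1)}n$. If $(b+1)m>N$, Theorem 1 is trivial for a large enough $c$. So assume $(b+1)m\le N$.

### 3.1 Two set systems

Let $U=\mathbb F_s\times\mathbb F_s$. Let $U_1,\dots,U_N\subseteq U$ be the graphs of $N$ distinct polynomials of degree at most $\lambda$. Then $|U_i|=s$, and $|U_i\cap U_j|\le\lambda$ for $i\ne j$.

Call an index $i$ *heavy* for $W\subseteq U$ if $|U_i\cap W|>s/(2b)$.

**Lemma 7.** If $|W|\le(b-1)s$, then fewer than $2b^2$ indices are heavy for $W$.

*Proof.* Otherwise, inclusion–exclusion on $2b^2$ heavy indices gives
$$|W|>2b^2\cdot\frac{s}{2b}-\binom{2b^2}{2}\lambda\ge bs-2b^4\lambda\ge(b-1)s. \qquad ∎$$

**Lemma 8.** There are nonempty sets $e_1,\dots,e_m\subseteq U$ with the following property. Let $W\subseteq U$, and let $J\subseteq[N]$ contain no index that is heavy for $W$. If $|W|/s+|J|\le b$, then some $e_k$ is disjoint from $W$ and meets $U_i$ for every $i\in J$.

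*Proof.* Form a random set $e$ by including each point of $U$ independently with probability $1-2^{-1/s}$. Then $e$ misses a given set $Y$ with probability $2^{-|Y|/s}$.

Fix $W$ and $J$ as in the statement. For $i\in J$, the set $e$ meets $U_i\setminus W$ with probability at least
$$1-2^{-1+1/(2b)}\ge\tfrac12\left(1-\tfrac1{2b}\right),$$
since $2^x\le1+x$ on $[0,1]$. These events are increasing, so they are positively correlated by Harris's inequality. They are jointly independent of $e\cap W$. Hence $e$ works for $(W,J)$ with probability at least
$$2^{-|W|/s-|J|}\left(1-\tfrac1{2b}\right)^{b}\ge2^{-b-1}.$$

Take $m$ independent samples. They all fail for $(W,J)$ with probability at most $\exp(-2s^2)$. There are at most $2^{s^2}(N+1)^b\le4^{s^2}$ pairs $(W,J)$. Some sample is empty with probability at most $m2^{-s}$. The total failure probability is at most $4^{s^2}\exp(-2s^2)+m2^{-s}<1$. ∎

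### 3.2 Proof of Theorem 1

**The graph.** Make $U$ a clique and fix $u_0\in U$. Each player $p$ has a set $P_p$ containing two kinds of vertices.

- *Labels* $\ell_{p,1},\dots,\ell_{p,N}$. They form a clique, and $\ell_{p,1}$ is adjacent to $u_0$.
- *Elements*: $b+1$ copies of each $e_k$. A copy of $e_k$ is adjacent to the points of $e_k\subseteq U$. It is adjacent to $\ell_{p,i}$ exactly when $i\in A_p$ and $e_k\cap U_i=\emptyset$. It has no other neighbours.

This uses at most $s^2+2n/3\le n$ vertices. Pad to $n$ with dummy vertices, each having neighbourhood $U$. Every vertex is within distance 2 of $u_0$, so the diameter is at most 4.

Player 1 also simulates $U$ and the dummies. The label–element edges form the dense amplifiers, and none of them crosses the cut. The cut is fixed and has at most
$$s\big((b+1)ms^2+1\big)\le 4^\alpha\log^{O(1)}n$$
edges.

**YES instances.** Let $i$ be the common element. We claim that $U_i\cup\{\ell_{p,i}:p\in[s]\}$ is dominating. It meets every clique above and dominates the dummies. Player $p$'s copy of $e_k$ is dominated by $U_i$ if $e_k\cap U_i\neq\emptyset$, and by $\ell_{p,i}$ otherwise. So the optimum is at most $2s$.

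**NO instances.** Suppose $D$ is a dominating set with $|D|\le2\alpha s\le(b-1)s$. Let $W=D\cap U$.

The sets $A_p$ are pairwise disjoint. By Lemma 7, at least $s-2b^2$ players hold no index that is heavy for $W$. One such player $p$ has $|D\cap P_p|\le(|D|-|W|)/(s-2b^2)$. Since $s\ge2b^3$,
$$\frac{|W|}{s}+|D\cap P_p|\le\frac{(b-1)s}{s-2b^2}\le b. \tag{1}$$

Apply Lemma 8 to $W$ and $J=\{i\in A_p:\ell_{p,i}\in D\}$. The resulting $e_k$ misses $W$ and meets every $U_i$ with $i\in J$. Player $p$'s copies of $e_k$ therefore have no neighbour in $D$. All $b+1$ copies must belong to $D$, contradicting (1).

So every dominating set in a NO instance has more than $2\alpha s$ vertices. Lemma 6 gives the theorem. ∎

**Remark.** Adding $u_0$ and all the $\ell_{p,1}$ makes the YES solution connected, with size at most $4s$. Hence $o(\log n)$-approximation of minimum *connected* dominating set also needs $n^{1-o(1)}$ rounds. Ghaffari [Gha14] achieved ratio $O(\log n)$ for that problem in $\tilde O(\sqrt n+\mathrm{diameter})$ rounds, and asked whether unlimited local computation allows ratio $o(\log n)$ in nontrivial time.

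## 4. Independent set and vertex cover

One construction proves Theorems 2 and 3. It has $K\ge7$ players. All distances between strings are relative Hamming distances.

### 4.1 Tools

**Fact B** (Spielman [Spi96]). There is a constant $\delta>0$ such that, for every $\ell$, there is a systematic code $E:\{0,1\}^\ell\to\{0,1\}^{O(\ell)}$ of distance at least $\delta$ with an encoding circuit of size $O(\ell)$.

We write $E$ for all message lengths. Since the code is systematic, a linear-size circuit can recognize a codeword and read its message. Set $\gamma=\delta/5$.

**Fact C** (quasilinear PCPs of proximity; Ben-Sasson and Sudan [BS08], Dinur [Din07]). For each constant $\gamma>0$ there are constants $q$ and $\eta>0$ as follows. Every satisfiable Boolean circuit of size $M$, counting inputs, has a list of at most $M\log^{O(1)}M$ *checks*. Each check is a predicate on at most $q$ bits of the input and of an auxiliary proof string. Moreover:

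- every accepted input has a proof that satisfies all the checks;
- if an input and a proof violate less than an $\eta$ fraction of the checks, then the input is within distance $\gamma$ of an accepted input.

For a circuit with two input strings, we may require closeness in each string separately. To see this, repeat the shorter string until both parts make up at least a third of the input, and let the circuit also test that the copies agree. Apply Fact C with $\gamma/3$, and then identify the copies in the checks. Fix $q$ and $\eta\le\gamma$ that work for both versions.

Set $\rho=\lceil\eta^{-1}\ln(6K)\rceil$.

**Lemma 9 (disperser).** Let $\Omega$ and $\mathcal T$ be nonempty finite sets with $|\mathcal T|\ge K|\Omega|$. One can assign a $\rho$-tuple from $\Omega$ to each member of $\mathcal T$ so that the following holds. If more than $|\mathcal T|/K$ of the tuples miss a set $Y\subseteq\Omega$, then $|Y|<\eta|\Omega|$.

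*Proof.* Choose the tuples independently and uniformly. Let $u=\lceil|\mathcal T|/K\rceil\ge|\Omega|$. The probability that some $u$ tuples all miss some set of density at least $\eta$ is at most
$$2^{|\Omega|}\binom{|\mathcal T|}{u}e^{-\eta\rho u}\le\left(\frac{2eK}{6K}\right)^u<1. \qquad ∎$$

### 4.2 Directions and tags

We need a set of *directions* $\mathcal W\subseteq\{0,\dots,C-1\}^d$ and positive integers $R,g$ such that
$$\langle w,w\rangle=R,\qquad 0\le\langle w,w'\rangle\le(1-1/g)R\quad\text{for distinct }w,w'\in\mathcal W .$$
We use two such families.

- **Sphere family.** Take all vectors having the most common nonzero squared norm $R$, and let $g=R\le dC^2$. Then $|\mathcal W|\ge(C^d-1)/(dC^2)$.
- **Code family.** For each $i\in\{0,1\}^k$, take $E(i)$ followed by its complement. Then $|\mathcal W|=2^k$, $C=2$, $d=O(k)$, $R=d/2$ and $g=\lceil1/\delta\rceil$.

Let $Z=\{1,\dots,dCK\}^d$ be the set of *positions*. The *tag* of direction $w$ at position $z$ is
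$$\tau_w(z)=\lfloor g\langle z,w\rangle/R\rfloor \bmod gK .$$

**Lemma 10.** Let $w\in\mathcal W$.

- (a) Suppose $z'-z=cw$ for an integer $c$ with $0<|c|<K$. If $w'\in\mathcal W$ has the same tags as $w$ at both $z$ and $z'$, then $w'=w$.
- (b) $Z$ can be partitioned into at most $2|Z|/K$ *$w$-segments*, that is, sets $\{z,z+w,\dots,z+cw\}$ with $0\le c<K$.

*Proof.* (a) Assume $c>0$ by symmetry. Before reduction modulo $gK$, the tag of $w$ increases by exactly $gc$ from $z$ to $z'$. The tag of any $w'\ne w$ increases by an integer in $[0,(g-1)c]$. Since $(g-1)c<gc<gK$, the two increases differ modulo $gK$.

(b) Each maximal progression in $Z$ with difference $w$ starts at a point $z$ with $z-w\notin Z$. There are at most $dC(dCK)^{d-1}=|Z|/K$ such points. Cut each progression into segments of $K$ points and at most one shorter segment. ∎

### 4.3 One player's graph

Assume $n\ge|Z|$. The universe for disjointness is $\mathcal W\times Z$. Its members $(w,j)$ are written as strings of $O(\log n)$ bits.

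View a player's set $A$ as a table. Row $w$ is the string $X_w\in\{0,1\}^Z$ with $X_w(j)=1$ exactly when $(w,j)\in A$.

We use two strings of Boolean variables, $y$ and $x$. Their intended values are $y=E(w,j)$ and $x=E(X_w)$ for some $(w,j)\in A$. Thus $|y|=O(\log n)$ and $|x|=O(|Z|)$.

**Circuits.** Call a tag $a$ *admissible* at $z$ if $a=\tau_w(z)$ for some $w\in\mathcal W$. Consider the following circuits, none of which depends on $A$.

- The *main circuit* accepts $(y,x)$ if $y=E(w,j)$ and $x=E(X)$ for some $(w,j)\in\mathcal W\times Z$ and some $X\in\{0,1\}^Z$ with $X(j)=1$.
- For each $z$ and each admissible $a$, the *$(z,a)$-circuit* accepts $y$ if $y=E(w,j)$ for some $(w,j)\in\mathcal W\times Z$ with $\tau_w(z)=a$.

For both direction families, the main circuit has size $|Z|\log^{O(1)}n$ and the other circuits have size $\log^{O(1)}n$. Apply Fact C to each circuit, giving each its own proof variables. All circuits share the variables $y$.

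**Tests.** Let $h=K\lceil\log^{c'}n\rceil$ for a large enough constant $c'$. A *test* is a pair $(z,\omega)\in Z\times[h]$. Let $S=|Z|h$ be the number of tests.

Apply Lemma 9 three times, with $\mathcal T$ the set of all tests. This gives each test a tuple of main checks, a tuple of coordinates of $x$, and a tuple of coordinates of $y$.

For each admissible $(z,a)$, also apply Lemma 9 with $\mathcal T=[h]$. This gives each $\omega$ a tuple of checks of the $(z,a)$-circuit. The choice of $h$ ensures the size hypothesis in every application.

The *scope* of $(z,\omega,a)$ is the set of variables that occur in its four tuples. It has at most $(2q+2)\rho=O(\log K)$ members.

**Vertices.** The set $V$ consists of all quadruples $(z,\omega,a,\beta)$. Here $(z,\omega)$ is a test, $a$ is admissible at $z$, and $\beta$ is an assignment to the scope that satisfies both tuples of checks. The set $V$ does not depend on $A$, and
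$$|V|\le FS,\qquad\text{where } F=gK\cdot2^{(2q+2)\rho}=gK^{O(1)}. \tag{2}$$

**Edges.** In the graph $H(A)$, vertices $(z,\omega,a,\beta)$ and $(z',\omega',a',\beta')$ are adjacent if one of the following rules applies, in either order.

- *Conflict.* Either $z=z'$ and $a\ne a'$, or $\beta$ and $\beta'$ disagree on a common variable.
- *Lookup.* There are $w\in\mathcal W$ and an integer $c$ with $0<|c|<K$ such that
$$z'-z=cw,\qquad a=\tau_w(z),\qquad a'=\tau_w(z'),$$
and $\beta$ disagrees with $E(X_w)$ on some variable of $x$.

The lookup edges store the input. By the conflict rule, an independent set contains at most one vertex per test, so its size is at most $S$.

**Lemma 11 (completeness).** If $(w,j)\in A$, then $H(A)$ has an independent set of size $S$ whose assignments all agree with $y=E(w,j)$.

*Proof.* Set $y=E(w,j)$ and $x=E(X_w)$. Fix valid proofs for the main circuit and for every $(z,\tau_w(z))$-circuit. For each test $(z,\omega)$, take the vertex with tag $\tau_w(z)$ whose $\beta$ is the restriction of this assignment.

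There are no conflict edges among these vertices. By Lemma 10(a), the direction witnessing a lookup edge among them would have to be $w$. But every chosen $\beta$ agrees with $E(X_w)$. ∎

Set $\mu=S/(K|y|)$.

**Lemma 12 (soundness).** Let $I$ be independent in $H(A)$ with $|I|>4S/K$. Then there is $(w,j)\in A$ with the following property. For all but a $2\gamma$ fraction of the coordinates $r$ of $y$, at least $\mu$ vertices of $I$ assign the value $E(w,j)_r$ to $y_r$.

*Proof.* The assignments in $I$ are mutually consistent. Extend them arbitrarily to all variables, and write $\hat y,\hat x$ for the resulting values of $y,x$.

*Step 1: decode a pair.* The tuple of main checks of every vertex in $I$ misses the set of violated main checks. Since $|I|>S/K$, Lemma 9 shows that less than an $\eta$ fraction of the main checks are violated. By Fact C, there are $(w,j)\in\mathcal W\times Z$ and $X$ such that
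$$\operatorname{dist}(\hat y,E(w,j))\le\gamma,\qquad \operatorname{dist}(\hat x,E(X))\le\gamma,\qquad X(j)=1 .$$

*Step 2: popular positions have correct tags.* Call $z$ *popular* if more than $h/K$ vertices of $I$ have position $z$. These vertices have a common tag $a$ and distinct values of $\omega$.

Apply Lemma 9 and Fact C to the $(z,a)$-circuit. They show that $\hat y$ is within $\gamma$ of some $E(w',j')$ with $\tau_{w'}(z)=a$. Since $2\gamma<\delta$, we have $(w',j')=(w,j)$. Hence $a=\tau_w(z)$.

*Step 3: $X$ is the true row.* Partition $Z$ into $w$-segments as in Lemma 10(b). Unpopular positions carry at most $S/K$ vertices of $I$. Positions that are the only popular one in their segment carry at most $(2|Z|/K)h=2S/K$ vertices.

So more than $S/K$ vertices of $I$ lie at a popular position whose segment contains another popular position. Take any such vertex, together with a vertex of $I$ at the other position. By Step 2, both have the tags of $w$. They are not joined by a lookup edge, so the first vertex agrees with $E(X_w)$ on every $x$-variable in its scope.

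Therefore more than $S/K$ of the $x$-tuples miss the set of coordinates where $\hat x$ and $E(X_w)$ differ. Lemma 9 gives $\operatorname{dist}(\hat x,E(X_w))<\eta\le\gamma$. Since $2\gamma<\delta$, it follows that $X=X_w$. As $X(j)=1$, we conclude that $(w,j)\in A$.

*Step 4: most coordinates of $y$ occur often.* Call $r$ *rare* if fewer than $\mu$ vertices of $I$ have $y_r$ in their scope. At most $|y|\mu=S/K$ vertices of $I$ have a rare coordinate in their scope. So more than $S/K$ of the $y$-tuples miss the rare coordinates.

By Lemma 9, less than a $\gamma$ fraction of the coordinates are rare. Also, $\hat y$ differs from $E(w,j)$ on at most a $\gamma$ fraction. Every remaining coordinate has the required property. ∎

### 4.4 Joining the players

Choose $\Gamma\subseteq V\times V$ that meets $Y\times Y'$ for all $Y,Y'\subseteq V$ with $|Y|,|Y'|\ge\mu$. A sample of $\lceil2|V|^3/\mu^2\rceil$ uniform pairs fails to do so with probability at most $4^{|V|}e^{-2|V|}<1$. By (2), we can therefore take
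$$|\Gamma|\le|Z|(gK\log n)^{O(1)}.$$

Form $G_0$ from disjoint copies of $H(A_1),\dots,H(A_K)$. For $p<p'$ and $(u,v)\in\Gamma$, join player $p$'s copy of $u$ to player $p'$'s copy of $v$ if they assign different values to some variable of $y$. These edges do not depend on the inputs.

**Lemma 13.** The independence number of $G_0$ is $KS$ in a YES instance and at most $5S$ in a NO instance.

*Proof.* In a YES instance, apply Lemma 11 to the common element for each player. All chosen vertices agree with one value of $y$, so their union is independent.

In a NO instance, suppose an independent set has more than $4S/K$ vertices in each of two players $p<p'$. Lemma 12 gives an element of $A_p$ and an element of $A_{p'}$. These elements are distinct, so their codewords differ on at least a $5\gamma$ fraction of the coordinates.

At most a $4\gamma$ fraction of the coordinates are exceptional for one of the two players. So there is a coordinate $r$ such that at least $\mu$ selected vertices of $p$ give $y_r$ one value, and at least $\mu$ selected vertices of $p'$ give it the other. Some pair of these vertices lies in $\Gamma$ and is an edge, a contradiction.

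Thus at most one player contributes more than $4S/K$ vertices, and that player contributes at most $S$. The total is at most $5S$. ∎

To obtain $G$, add a clique of *hubs* $o_1,\dots,o_K$. The hub $o_p$ belongs to player $p$ and is adjacent to all of that player's vertices. Pad to $n$ vertices with dummies that belong to player 1 and are adjacent to $o_1$. For MaxIS the dummies form a clique, and for MVC they are pairwise nonadjacent. The diameter is at most 3.

The number of vertices before padding and the size of the cut are both at most $|Z|(gK\log n)^{O(1)}$. The disjointness universe has size $|\mathcal W||Z|$. Lemma 6 now gives the following.

**Proposition 14.** There is an absolute constant $c_0$ with the following property. Let $P=(gK\log n)^{c_0}$. If $|Z|P\le n$, then $G$ can be built on exactly $n$ vertices. Any approximation problem that satisfies condition 3 of Lemma 6 on these graphs needs $\Omega(|\mathcal W|/P)$ rounds.

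### 4.5 Proof of Theorem 2

Take $K=\lfloor6\alpha\rfloor+1$. In a YES instance, an $\alpha$-approximate independent set has at least $KS/\alpha>6S$ vertices. In a NO instance, every independent set has at most $5S+2\le6S$ vertices. It remains to choose the directions.

Set
$$\Lambda=\log(K\log n),\qquad \Phi=\sqrt{\Lambda\log n},\qquad c_1=4c_0+2 .$$
We must prove a lower bound of $n2^{-O(\Phi)}$. This is trivial if $\Phi>(\log n)/(2c_1)$, so assume otherwise. Then $\Lambda\le\Phi$.

Use the sphere family with
$$d=\left\lceil\frac{\log n}{\Phi}\right\rceil,\qquad C=\left\lfloor\big(n2^{-c_1\Phi}\big)^{1/d}\right\rfloor .$$
We have $d\le2(\log n)/\Phi=2\Phi/\Lambda$ and $d\le\log n$. The number inside the floor lies between $2^{\Phi/4}$ and $2^\Phi$, so $2\le C\le2^\Phi$. Consequently,
$$|Z|=C^d(dK)^d\le n2^{-c_1\Phi}\,2^{d\Lambda}\le n2^{-4c_0\Phi},$$
$$gK\log n\le dC^2\,2^{\Lambda}\le2^{4\Phi}.$$
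Hence $P\le2^{4c_0\Phi}$ and $|Z|P\le n$.

Finally, $C^d\ge2^{-d}\,n2^{-c_1\Phi}$, so $|\mathcal W|\ge n2^{-O(\Phi)}$. Proposition 14 gives the theorem. ∎

### 4.6 Proof of Theorem 3

Take $K=7$ and use the code family. Then the number $F$ in (2) is an absolute constant. Set $\varepsilon_0=1/(7F)$, and let $n_0=|V(G_0)|\le7FS$.

In a YES instance, take the hubs together with the complement in $G_0$ of a maximum independent set of $G_0$. This is a vertex cover of $G$ of size $n_0-7S+7\le n_0-6S$.

In a NO instance, every vertex cover has size at least $n_0-5S$. Since $\varepsilon_0n_0\le S$,
$$(1+\varepsilon_0)(n_0-6S)<n_0-5S ,$$
so condition 3 of Lemma 6 holds.

Choose $k=\lfloor c_2\log n/\log\log n\rfloor$ for a small constant $c_2>0$. Then $|Z|=(14d)^d=2^{O(k\log k)}\le\sqrt n$ and $P=\log^{O(1)}n$. Proposition 14 gives a lower bound of $\Omega(2^k/P)=n^{\Omega(1/\log\log n)}$. ∎

## 5. Matching upper bounds

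Elect a leader and build a BFS tree in $O(n)$ rounds. By pipelining, the leader can then gather or broadcast $M$ words of $O(\log n)$ bits in $O(n+M)$ rounds.

### Proof of Theorem 4(a)

We adapt element sampling from streaming set cover [DIMV14]. For each power of two $k<2n$, do the following.

1. The leader selects $k$ independent uniform vertices. With high probability, every vertex they leave undominated has a closed neighbourhood of size at most $3(n/k)\ln n$.
2. Repeat the following $r$ times, stopping early if all vertices are dominated. The leader learns the set $Y$ of undominated vertices. It draws $\lceil(k+3)n^{1/r}\ln n\rceil$ independent uniform samples from $Y$ and gathers their neighbourhoods. It then selects at most $k$ further vertices that dominate the sample. If there are no such vertices, it abandons this value of $k$.

Output the smallest dominating set found. Each repetition gathers $O(n^{1+1/r}\log^2n)$ words, which gives the time bound.

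Consider the value $k$ with $\mathrm{OPT}\le k<2\,\mathrm{OPT}$. It is never abandoned. A fixed set that leaves at least $n^{-1/r}|Y|$ vertices of $Y$ undominated dominates the sample with probability at most $n^{-k-3}$. There are at most $n^k$ nonempty sets of size at most $k$.

So, with high probability, each repetition shrinks $Y$ by a factor greater than $n^{1/r}$. After $r$ repetitions $Y$ is empty, and at most $(r+1)k<2(r+1)\,\mathrm{OPT}$ vertices have been selected. ∎

### Proof of Theorem 4(b)

We partition the vertices into fewer than $2^{3r+1}$ classes and find a maximum independent set in the subgraph induced by each class. The largest of these sets has the required ratio.

We use Karger's sampling theorem [Kar99] in the following form. There is an integer $L=\Theta(\log n)$ such that a $\lambda$-edge-connected graph on at most $n$ vertices stays connected, with probability at least $1-n^{-10}$, when each edge is kept independently with probability $L/\lambda\le1$. Using random edge partitions for broadcast follows [CGK14].

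The *$\lambda$-blocks* of a graph are its maximal $\lambda$-edge-connected induced subgraphs, with single vertices allowed. They partition the vertex set.

Any $j$ blocks have at most $\lambda(j-1)$ edges between them. Indeed, if $j\ge2$, their union has a cut with fewer than $\lambda$ edges. This cut splits no block, so induction applies to its two sides.

Let $b=2n^{1/r}$. Starting with all vertices, process a set $W$ as follows. Let $m$ be the number of edges of $G[W]$.

**Base case.** If $m\le nb^2L$, make $W$ a class and solve it at the leader.

**Learning the blocks.** Otherwise set $\chi=\lfloor m/(nb^2L)\rfloor$ and $\lambda=\chi L\le m/(nb^2)$. Give each edge of $G[W]$ an independent uniform colour from $[\chi]$. With high probability, every colour has $O(nb^2L)$ edges, and every $\lambda$-block of $G[W]$ is connected in every colour.

Each connected component of each colour broadcasts its edge list to its own vertices. The colours use disjoint edges, so this takes $O(nb^2L)$ rounds in parallel. Each vertex now knows a subgraph of $G[W]$ that contains its whole block. It recovers that block as its $\lambda$-block in the subgraph it knows.

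**Recursion.** Call a block *large* if it has at least $\lambda b$ vertices. Split $W$ into three sets:

- $W_1$, the vertices of large blocks that have a neighbour in another large block;
- $W_2$, the vertices of blocks that are not large;
- $W_0$, all remaining vertices.

These sets can be identified and announced in $O(n)$ rounds. Every component of $G[W_0]$ lies inside one block, so its vertices can solve it locally with a fixed tie-breaking rule. Make $W_0$ a class, and recurse on $W_1$ and $W_2$.

There are at most $|W|/(\lambda b)$ large blocks, so $|W_1|\le2|W|/b$. The graph $G[W_2]$ has at most
$$n\lambda b/2+n\lambda\le n\lambda b\le m/b$$
edges. In both recursive calls, the product of the vertex count and the edge count therefore falls by a factor of at least $b/2=n^{1/r}$.

This product starts below $n^3$, so the recursion has depth at most $3r$. There are fewer than $2^{3r+1}$ calls. Each creates one class and takes $O(n^{1+2/r}\log n)$ rounds. A union bound over calls, blocks and colours completes the proof. ∎

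## 6. What remains open

For MDS, the best ratio in polylogarithmic time lies asymptotically between $\frac12\log_2n\approx0.72\ln n$ and $\ln n$. The leading constant is not determined here. For MaxIS, the exact trade-off at polynomial ratios is open. For MVC, Theorem 3 rules out an approximation scheme, but it does not decide whether ratio $2-\varepsilon$ is achievable in polylogarithmic time.

## References

- [BCD+19] N. Bachrach, K. Censor-Hillel, M. Dory, Y. Efron, D. Leitersdorf, A. Paz. Hardness of distributed optimization. PODC 2019. arXiv:1905.10284.
- [Beh46] F. Behrend. On sets of integers which contain no three terms in arithmetical progression. PNAS, 1946.
- [BS08] E. Ben-Sasson, M. Sudan. Short PCPs with polylog query complexity. SIAM J. Comput., 2008.
- [CD18] K. Censor-Hillel, M. Dory. Distributed spanner approximation. PODC 2018. arXiv:1802.03160.
- [CGK14] K. Censor-Hillel, M. Ghaffari, F. Kuhn. Distributed connectivity decomposition. PODC 2014.
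- [CKP17] K. Censor-Hillel, S. Khoury, A. Paz. Quadratic and near-quadratic lower bounds for the CONGEST model. DISC 2017.
- [CKS03] A. Chakrabarti, S. Khot, X. Sun. Near-optimal lower bounds on the multi-party communication complexity of set disjointness. CCC 2003.
- [CL23] Y.-J. Chang, Z. Li. The complexity of distributed approximation of packing and covering integer linear programs. PODC 2023. arXiv:2305.01324.
- [DIMV14] E. Demaine, P. Indyk, S. Mahabadi, A. Vakilian. On streaming and communication complexity of the set cover problem. DISC 2014.
- [Din07] I. Dinur. The PCP theorem by gap amplification. J. ACM, 2007. See also O. Goldreich, O. Meir, Bridging a small gap in the gap amplification of assignment testers.
- [EGK20] Y. Efron, O. Grossman, S. Khoury. Beyond Alice and Bob: improved inapproximability for maximum independent set in CONGEST. PODC 2020. arXiv:2003.07427.
- [FFK21] S. Faour, M. Fuchs, F. Kuhn. Distributed CONGEST approximation of weighted vertex covers and matchings. OPODIS 2021. arXiv:2111.10577.
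- [FGL+96] U. Feige, S. Goldwasser, L. Lovász, S. Safra, M. Szegedy. Interactive proofs and the hardness of approximating cliques. J. ACM, 1996.
- [FHY26] N. Fleming, M. Hopkins, Y. Yoshida. Sensitivity and locality lower bounds via low-soundness Label Cover. arXiv:2604.02582, 2026.
- [FLN+02] E. Fischer, E. Lehman, I. Newman, S. Raskhodnikova, R. Rubinfeld, A. Samorodnitsky. Monotonicity testing over general poset domains. STOC 2002.
- [Gha14] M. Ghaffari. Near-optimal distributed approximation of minimum-weight connected dominating set. ICALP 2014. arXiv:1404.7559.
- [GKM17] M. Ghaffari, F. Kuhn, Y. Maus. On the complexity of local distributed graph problems. STOC 2017.
- [GS14] M. Göös, J. Suomela. No sublogarithmic-time approximation scheme for bipartite vertex cover. Distributed Computing, 2014.
- [JRS02] L. Jia, R. Rajaraman, T. Suel. An efficient distributed algorithm for constructing small dominating sets. Distributed Computing, 2002.
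- [Kar99] D. Karger. Random sampling in cut, flow, and network design problems. Math. Oper. Res., 1999.
- [KMW06] F. Kuhn, T. Moscibroda, R. Wattenhofer. The price of being near-sighted. SODA 2006.
- [KMW16] F. Kuhn, T. Moscibroda, R. Wattenhofer. Local computation: lower and upper bounds. J. ACM, 2016.
- [LY94] C. Lund, M. Yannakakis. On the hardness of approximating minimization problems. J. ACM, 1994.
- [Nis02] N. Nisan. The communication complexity of approximate set packing and covering. ICALP 2002.
- [RS78] I. Ruzsa, E. Szemerédi. Triple systems with no six points carrying three triangles. Colloq. Math. Soc. János Bolyai 18, 1978.
- [Spi96] D. Spielman. Linear-time encodable and decodable error-correcting codes. IEEE Trans. Inf. Theory, 1996.
- [Zuc96] D. Zuckerman. On unapproximable versions of NP-complete problems. SIAM J. Comput., 1996.
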